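# A proof of the Globevnik–Stout conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Globevnik and Stout conjectured in 1991 that a continuous function on the boundary of a convex domain $D\subset\mathbb C^n$ extends holomorphically to $D$ if it extends along every complex line tangent to a fixed convex subdomain $D_0\Subset D$. We prove this. More generally, $D$ may be any bounded Lipschitz domain, and $\overline{D_0}$ may be replaced by any convex body that does not meet $bD$.

## 1. Introduction

Let $D\subset\mathbb C^n$ be a bounded open set and let $f\in C(bD)$. We say that $f$ *extends along* a complex line $\ell$ if there is a holomorphic function $F_\ell$ on $\ell\cap D$ that tends to $f(x)$ at every boundary point $x$ of $\ell\cap D$ in $\ell$.

For smooth domains and $n\ge2$, Stout [St] proved that if $f$ extends along all complex lines, then $f$ extends holomorphically to $D$. Agranovsky and Semenov [AS] showed that the lines meeting an open subset of $D$ suffice. Kytmanov and Myslivets [KM] treated the lines meeting a germ of a generating manifold. The following conjecture concerns a family of real codimension one in the space of lines.

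**Conjecture** (Globevnik–Stout [GS]; see [D2, Conjecture 1]). *Let $D_0\Subset D$ be bounded convex domains in $\mathbb C^n$, $n\ge 2$, with $C^2$ boundaries. If $f\in C(bD)$ extends along every complex line tangent to $bD_0$, then $f$ extends holomorphically to $D$.*

The question was raised independently by Agranovsky (see [A1]). To my knowledge, the best previous results are the following.

* Nagel and Rudin [NR] settled the case of concentric balls.
* Dinh [D1] proved the conjecture for $f\in C^1$, provided that the curves $\ell\cap bD$ are not "almost real analytic".
* Baracco, Tumanov and Zampieri [BTZ] proved an analogue for continuous $f$, with Kobayashi extremal discs in place of lines. It gives the conjecture when $D$ is a ball and $D_0$ is strongly convex.
* Agranovsky [A1, A2] proved it when $f$, $bD$ and $bD_0$ are real analytic and both domains are strictly convex.

A *convex body* is a compact convex set $K$ with nonempty interior $K^\circ$. A complex line *supports* $K$ if it meets $K$ but not $K^\circ$. When $bK$ is $C^1$, these are exactly the complex tangent lines.

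**Theorem.** *Let $D\subset\mathbb C^n$, $n\ge2$, be a bounded domain with Lipschitz boundary, and let $K$ be a convex body with $K\cap bD=\emptyset$. If $f\in C(bD)$ extends along every complex line supporting $K$, then $f$ extends to a function continuous on $\overline D$ and holomorphic in $D$.*

Bounded convex domains are Lipschitz. Taking $K=\overline{D_0}$ therefore proves the conjecture, with no smoothness or strict convexity assumption on either domain. The theorem also covers nonconvex $D$, disconnected $bD$, and bodies $K$ outside $D$.

The hypotheses $K^\circ\neq\emptyset$ and $K\cap bD=\emptyset$ cannot simply be dropped. The function $|z_1|^2$ on the unit sphere extends along every line through the origin. If $K^\circ$ meets $bD$, the supporting lines do not see the values of $f$ on $K^\circ\cap bD$.

**Method.** The starting point is an idea used by Della Sala and Saracco [DS, Lemmas 3.6, 3.8, 3.9] for the Harvey–Lawson boundary problem. The moments of a family of slices depend holomorphically on the slicing parameter, so their vanishing propagates from slices where it is evident.

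We apply this idea in the space of lines of $\mathbb C^2$. The supporting lines through a point $p$ form a cycle $\gamma_p\subset\mathbb P^1$, which carries the function $\ell\mapsto F_\ell(p)$. Its moments satisfy Cauchy–Riemann equations in $p$, and propagation shows that its Cauchy integral is constant on one side of $\gamma_p$. On the other side, the derivative of the Cauchy integral is bianalytic along complex lines. It also vanishes on the boundary and satisfies a second family of moment conditions. A uniqueness theorem in one variable, Proposition 2, forces it to vanish. The jump of the Cauchy integral is then the required extension.

Collecting the $F_\ell$ into one function, and using the shrinking of the cycles at $bK$, are ideas that appear for extremal discs in [BTZ]. The obstruction that Proposition 2 removes is a meromorphic extension of $\bar z$ from the boundary of a slice. It was identified, and excluded by hypothesis, in [D1].

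## 2. Preliminaries

We write $\mathcal H^k$ for Hausdorff measure and $\mathbb B(x,r)$ for an open ball. Integrals of functions are with respect to Lebesgue measure unless indicated otherwise. Derivatives are taken in the sense of distributions.

Let $\Omega\subset\mathbb R^N$ be open. Call $x\in b\Omega$ *flat* if there is a unit vector $\nu$ with the following property: for every $\varepsilon>0$ and all $p$ sufficiently close to $x$,

$$(p-x)\cdot\nu<-\varepsilon|p-x|\ \Rightarrow\ p\in\Omega,\qquad (p-x)\cdot\nu>\varepsilon|p-x|\ \Rightarrow\ p\notin\overline\Omega .$$

These truncated cones are the *inner* and *outer cones* at $x$. Call $\Omega$ *tame* if it is bounded, $\mathcal H^{N-1}(b\Omega)<\infty$, and $\mathcal H^{N-1}$-almost every boundary point is flat. Bounded Lipschitz domains are tame, by Rademacher's theorem. We use tame sets because the class is stable under generic slicing.

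We need four standard facts.

**(F1)** If $\mathcal H^{N-1}(b\Omega)<\infty$, then $\nabla 1_\Omega$ is a measure dominated by $\mathcal H^{N-1}|_{b\Omega}$ [AFP, Proposition 3.62].

**(F2)** Let $\Omega$ be tame and let $Y\subset b\Omega$ be $\mathcal H^{N-1}$-null. Let $L$ range over a family of parallel real $d$-planes. Alternatively, if $\Omega\subset\mathbb C^2$ and $0\notin\overline\Omega$, let $L$ range over the complex lines through $0$, with $d=2$. Then $\int\mathcal H^{d-1}(L\cap b\Omega)\,dL<\infty$. For almost every $L$, $\mathcal H^{d-1}$-almost every point of $L\cap b\Omega$ is a flat point outside $Y$ at which $L$ is transversal to the tangent hyperplane. In particular, almost every $L\cap\Omega$ is tame in $L$.

Indeed, the flat points form a rectifiable set, so Eilenberg's inequality and the coarea formula apply [Fe, 2.10.25, 3.2.22]. The coarea factor vanishes at the nontransversal points.

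**(F3)** Let $A\subset\mathbb C$ be tame and let $O$ be a component of $\mathbb C\setminus bA$. Let $b^*O$ be the set of flat points whose inner or outer cones lie in $O$. A bounded holomorphic function on $O$ has nontangential limits almost everywhere on $b^*O$. A holomorphic function on $O$ with nontangential limit $0$ on a subset of $b^*O$ of positive length vanishes identically.

Indeed, by taking unions of cones one covers $b^*O$ by the boundaries of countably many Lipschitz Jordan domains contained in $O$. On these the statements are the theorems of Fatou and Luzin–Privalov [Po, Chapter 6].

**(F4)** On $\mathbb C^n$, $n\ge2$, a $\bar\partial$-closed $(0,1)$-current whose coefficients are compactly supported measures equals $\bar\partial u$ for a unique compactly supported $u\in L^1$. This follows from [Hö, Theorem 2.3.1] by regularization; $u$ is the convolution with the Bochner–Martinelli kernel.

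**Lemma 1.** *Let $\Omega\subset\mathbb R^N$ be bounded and open, with $\mathcal H^{N-1}(b\Omega)<\infty$. Let $V$ be a bounded measurable complex vector field on $\Omega$ with $\operatorname{div}V=g\in L^\infty(\Omega)$. Suppose that*

$$\limsup_{r\to0}r^{-N}\int_{\mathbb B(x,r)\cap\Omega}|V|\le\eta\quad\text{for }\mathcal H^{N-1}\text{-a.e. }x\in b\Omega .$$

*Then for all $\varphi\in C_c^\infty(\mathbb R^N)$,*

$$\Big|\int_\Omega (V\cdot\nabla\varphi+g\varphi)\Big|\le C_N\,\eta\,\mathcal H^{N-1}(b\Omega)\,\|\varphi\|_\infty .$$

*In particular, if $\eta=0$, then $\operatorname{div}(V1_\Omega)=g1_\Omega$ on $\mathbb R^N$.*

*Proof.* Fix $\varepsilon>0$. Let $Y_j$ be the closed set of $x\in b\Omega$ such that $r^{-N}\int_{\mathbb B(x,r)\cap\Omega}|V|\le\eta+\varepsilon$ for all $r\le1/j$. Choose $j$ with $\mathcal H^{N-1}(b\Omega\setminus Y_j)<\varepsilon$, and let $\rho<1/(2j)$.

Cover $Y_j$ by balls centred on $Y_j$, with radii $r_i\le\rho$ and $\sum r_i^{N-1}\le C(\mathcal H^{N-1}(b\Omega)+\varepsilon)$. Cover the rest of $b\Omega$ by balls with radii $r_i\le\rho$ and $\sum r_i^{N-1}\le C\varepsilon$. Pass to a finite subcover of $b\Omega$.

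Take smooth functions $0\le\theta_i\le1$, equal to $1$ on the $i$th ball and supported in its double, with $|\nabla\theta_i|\le C/r_i$. Put $\chi=\prod(1-\theta_i)$. Then $\chi\varphi$ is a test function on $\Omega$, so

$$\Big|\int_\Omega\chi\,(V\cdot\nabla\varphi+g\varphi)\Big|\le\|\varphi\|_\infty\int_\Omega|V||\nabla\chi|\le C\|\varphi\|_\infty\Big((\eta+\varepsilon)(\mathcal H^{N-1}(b\Omega)+\varepsilon)+\varepsilon\|V\|_\infty\Big).$$

The set $\{\chi\ne1\}$ has volume $O(\rho)$. Let $\rho\to0$, and then $\varepsilon\to0$. ∎

## 3. A uniqueness theorem for bianalytic functions

**Proposition 2.** *Let $A\subset\mathbb C$ be tame, with $0\notin\overline A$. Let $H=U-\bar zB$, where $U$ and $B$ are holomorphic on $A$. Suppose that $H$ is bounded, that $H$ tends to $0$ at almost every point of $bA$, and that*

$$\int_A H\,z^j\,\bar z^{-m}=0\qquad(j\ge0,\ m\ge3).\tag{1}$$

*Then $H\equiv0$.*

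*Proof.* For $m\ge3$ put

$$u_m(z)=\frac1\pi\int_{\xi\in A}\frac{H(\xi)\,\bar\xi^{-m}}{z-\xi}.$$

This function is continuous on $\mathbb C$, and $\partial_{\bar z}u_m=H\bar z^{-m}1_A$. It satisfies $|u_m|\le C\rho^{-m}$, where $\rho=\operatorname{dist}(0,A)$ and $C$ is independent of $m$. By (1), it vanishes on the unbounded component of $\mathbb C\setminus\overline A$. Moreover,

$$|u_m(x+t)+u_m(x-t)-2u_m(x)|\le C_m|t|,\tag{2}$$

because the second difference $2t^2/(\xi(\xi^2-t^2))$ of the kernel $1/\xi$ has $L^1(\mathbb C)$ norm equal to a constant times $|t|$.

Call a component $A'$ of $A$ and a component $O$ of $\mathbb C\setminus\overline A$ *adjacent* if $b^*A'\cap b^*O$ has positive length.

**Claim.** *If $A'$ is adjacent to $O$ and every $u_m$ vanishes on $O$, then $H=0$ on $A'$.*

On $A'$ define, for $k\ge-1$,

$$W_k=B\bar z^{-k}-kH\bar z^{-k-1}-k(k+1)u_{k+2},$$

where the last term is omitted for $k=-1,0$. Thus $W_{-1}=U$ and $W_0=B$. Since $\partial_{\bar z}H=-B$, differentiation shows that every $W_k$ is holomorphic.

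Let $x\in b^*A'\cap b^*O$ be a point at which $H$ tends to $0$. Let $z\to x$ nontangentially in $A'$, and put $\delta=|z-x|$. Testing $B=-\partial_{\bar z}H$ against a radial bump function on a disc about $z$ of radius comparable to $\delta$ gives

$$B(z)=o(1/\delta).$$

The point $2x-z$ lies in an outer cone, so $u_m(2x-z)=u_m(x)=0$. By (2),

$$u_m(z)=O(\delta).$$

Hence $\bar z^kW_k=B-kH/\bar z+O(\delta)$ for each fixed $k$. For $k\ge0$ it follows that

$$\bar z^{2k}\big(W_{k-1}W_{k+1}-W_k^2\big)=-H^2/\bar z^2+O\big((1+|B|)\delta\big)\longrightarrow0 .$$

By (F3),

$$W_{k-1}W_{k+1}=W_k^2\quad\text{on }A'\qquad(k\ge0).\tag{3}$$

If $U\equiv0$ on $A'$, then (3) with $k=0$ gives $B\equiv0$, and the claim holds. Suppose instead that $U\not\equiv0$, and put $T=B/U$.

We first show that $T$ is bounded. This is clear if $B\equiv0$. Otherwise (3) gives $W_k=UT^{k+1}$ by induction. The definition of $W_k$ gives $|W_k(z)|\le C(z)(k+1)^2\rho^{-k}$ for $k\ge0$. Taking $k$th roots, we get $|T|\le1/\rho$ wherever $U\ne0$. So $T$ is bounded and holomorphic on $A'$.

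By (F3), $T$ has a nontangential limit $T^*(x)$ at almost every $x\in b^*A'$. Since $H=U(1-\bar zT)$ tends to $0$, the function $U$ has nontangential limit $0$ at almost every point where $T^*(x)\ne1/\bar x$. As $U\not\equiv0$, (F3) shows that $T^*(x)=1/\bar x$ almost everywhere on $b^*A'$.

The bounded function $\psi=z^{-2}(\bar z^{-1}-T)$ therefore has nontangential limit $0$ almost everywhere on $b^*A'$. At every flat point of $A$ outside $b^*A'$, the set $A'$ has density zero. Since $bA'\subset bA$, Lemma 1 applies on $A'$ to $V=\frac12(\psi,i\psi)$, with $\eta=0$. Taking $\varphi=1$ near $\overline A$, we get

$$0=\int_{A'}\partial_{\bar z}\psi=-\int_{A'}|z|^{-4}.$$

This contradiction proves the claim.

In the situation of the claim, each $u_m$ is holomorphic on $A'$ and vanishes on $b^*A'\cap b^*O$. By (F3) it vanishes on $A'$. By (F3) again, it vanishes on every component of $\mathbb C\setminus\overline A$ adjacent to $A'$.

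It remains to join each component of $A$ to the unbounded component of $\mathbb C\setminus\overline A$ by a finite chain of adjacencies. There are only countably many pairs of components. So almost every point of $bA$ is a flat point whose inner and outer cones lie in adjacent components. By (F2), almost every horizontal line meets $bA$ in finitely many points, all of this kind, and crosses transversally at each. Any such line through a given component of $A$ provides the chain. ∎

## 4. The supporting lines through a point

Let $K\subset\mathbb C^2$ be a convex body, and choose the origin so that $\mathbb B(0,r)\subset K$. Write $v\wedge p=v_1p_2-v_2p_1$. For $p\notin K$, partition the space $\mathbb P^1$ of directions into three sets:

* $\Delta_p$ consists of the $[v]$ such that $p+\mathbb Cv$ meets $K^\circ$;
* $\gamma_p$ consists of the $[v]$ such that $p+\mathbb Cv$ supports $K$;
* $\Delta'_p$ consists of the $[v]$ such that $p+\mathbb Cv$ misses $K$.

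The set $\Delta_p=\{[q-p]:q\in K^\circ\}$ is open and connected, and its boundary is $\gamma_p$.

The open set $\Delta_p'$ is also nonempty and connected. Indeed, a complex line missing $K$ lies in a real hyperplane missing $K$. Thus $\Delta'_p$ is the image of the convex cone $\{\nu:(q-p)\cdot\nu<0\text{ for all }q\in K\}$ under the map sending $\nu$ to its Hermitian orthogonal complement.

For a unit vector $v$, the distance from $0$ to $p+\mathbb Cv$ is $|v\wedge p|$. Therefore

$$|v\wedge p|\ge r\qquad(|v|=1,\ [v]\in\gamma_p).\tag{4}$$

We give $\mathbb P^1$ its spherical metric.

**Lemma 3.** *(a) For $p\notin K$ with $|p|\le R$, and any $Y\subset\mathbb P^1$,*

$$\mathcal H^1(\gamma_p\cap Y)\le C(r,R)\operatorname{diam}Y.$$

*(b) If $x$ is a flat boundary point of $K^\circ$, then $\mathcal H^1(\gamma_p)\to0$ as $p\to x$, $p\notin K$.*

*Proof.* (a) Let $[v]\in\gamma_p$, with $v=(q-p)/|q-p|$ and $q\in K$. By convexity, $[v+s(y-p)]\in\Delta_p$ for all $y\in K^\circ$ and $s>0$.

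Choose unitary coordinates with $v=(1,0)$, and write $-p=(c_1,c_2)$. By (4), $r\le|c_2|\le R$. Taking $y=(0,t)$ with $|t|<r$, we see that $\Delta_p$ contains the slopes $s(c_2+t)/(1+sc_1)$. It therefore contains the discs

$$\{a:|a-sc_2|<sr/2\},\qquad 0<s<s_0(r,R).$$

So every point of $\gamma_p$ is the vertex of an open sector in $\Delta_p$ whose aperture and radius are bounded below in terms of $r$ and $R$.

The same holds in each of two fixed coordinate discs covering $\mathbb P^1$. Sort the points of $\gamma_p$ into boundedly many classes, according to the approximate axis of the sector and the position of the point in a fine grid. No point of $\gamma_p$ lies in the sector of another. Hence each class lies on a Lipschitz graph with bounded constant, and (a) follows.

(b) Suppose that $p_j\to x$ and that $[v_j]\in\gamma_{p_j}$ converges to $[v]$. Then $x+\mathbb Cv$ misses $K^\circ$, so it lies in the tangent hyperplane at $x$. That hyperplane contains only one complex direction. Thus $\operatorname{diam}\gamma_p\to0$, and (a) applies. ∎

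For a smooth $1$-form $\omega$ on $\mathbb P^1$, define

$$\int_{\gamma_p}\omega=\int_{\Delta_p}d\omega.$$

By (F1), this is integration against a vector measure dominated by a constant multiple of $\mathcal H^1|_{\gamma_p}$. It therefore extends to bounded Borel forms along $\gamma_p$. It vanishes on smooth forms that are exact near $\gamma_p$. By the monotone class theorem, the integral is a Borel function of $p$ whenever $\omega$ is jointly Borel in $p$ and $[v]$.

## 5. Dimension two

**Proposition 4.** *Let $D\subset\mathbb C^2$ be a tame open set, and let $K$ be a convex body with $K\cap bD=\emptyset$. Suppose that $f\in C(bD)$ extends along every line supporting $K$. Then there is a holomorphic function $e$ on $D$ with*

$$|e|\le\|f\|_\infty,\qquad \bar\partial(e1_D)=f\,\bar\partial1_D .$$

The proof occupies this section. Choose the origin in $K^\circ$ and put $\Omega=D\setminus K$. Either $K\subset D$ or $K\cap\overline D=\emptyset$. In both cases $\Omega$ is tame and $0\notin\overline\Omega$.

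For $p\in\Omega$ and $[v]\in\gamma_p$, set

$$F(p,[v])=F_{p+\mathbb Cv}(p).$$

The maximum principle gives $|F|\le\|f\|_\infty$. The function $F$ is Borel. For example, Kakutani's formula gives $F(p,[v])=\mathbb E\,f(p+\beta_\tau v)$, where $\beta$ is planar Brownian motion started at $0$ and $\tau$ is the exit time of $p+\beta_tv$ from $D$.

### Boundary behaviour

**Lemma 5.** *(a) If $x\in bD$ is flat, then*

$$\int_{\gamma_p}|F(p,\cdot)-f(x)|\,d\mathcal H^1\to0\qquad(p\to x,\ p\in\Omega).$$

*(b) Let $x$ be any flat boundary point of $\Omega$. For $p\in\Omega$ near $x$, let $\omega_p$ be smooth $1$-forms that are exact near $\gamma_p$ and uniformly bounded on $\gamma_p$. Then $\int_{\gamma_p}F\omega_p\to0$ as $p\to x$.*

*Proof.* (a) Let $Y\subset\mathbb P^1$ be a compact set not containing the complex tangent direction at $x$. By Lemma 3(a), it suffices to show that $F(p,[v])\to f(x)$ uniformly for $[v]\in\gamma_p\cap Y$.

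Let $\nu$ be the outer normal at $x$. Choose unit representatives $v$ of the points of $Y$ so that $v\cdot\nu$ has a positive lower bound. Put $d=|p-x|$. By flatness there are $M\ge1$ and $t_0>0$, independent of $p$ and $v$, such that $p+tv\notin\overline D$ for $Md\le t\le t_0$.

For $Md<\rho<t_0/2$, consider the slit disc

$$S=\{|\zeta-Md|<\rho\}\setminus[Md,Md+\rho).$$

The harmonic measure of its circular boundary, seen from $0$, is at most $C(Md/\rho)^{1/2}$. The maximum principle on $\{\zeta\in S:p+\zeta v\in D\}$ gives

$$|F(p,[v])-f(x)|\le\sup_{bD\cap\mathbb B(x,3\rho)}|f-f(x)|+C\|f\|_\infty(Md/\rho)^{1/2}.$$

Let $d\to0$, and then $\rho\to0$.

(b) If $x\in bD$, use (a) and $\int_{\gamma_p}\omega_p=0$. If $x\in bK$, use Lemma 3(b). ∎

### Cauchy–Riemann equations for the moments

Let $p=(z,w)$ be any coordinates obtained from the original ones by an element of $SU(2)$. Such a change preserves $v\wedge p$. Associate with these coordinates the half-space

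$$P=\{\operatorname{Re}z>\max_K\operatorname{Re}z\}.$$

These half-spaces cover $\mathbb C^2\setminus K$. Write

$$v=(1,a),\qquad b=v\wedge p=w-az .$$

For $p\in P$, the set $\overline{\Delta_p}$ is bounded in the $a$-plane, locally uniformly in $p$. For a function $g(p,a)$ and $p\in\Omega\cap P$, put

$$\langle g\rangle(p)=\int_{\gamma_p}F(p,a)\,g(p,a)\,d\bar a .$$

**Lemma 6.** *Let $N\subset\Omega\cap P$ be open. Let $g$ be a rational function of $\bar a$ and $\bar b$ with no singularity on $\{(p,a):p\in N,\ a\in\gamma_p\}$. Then*

$$\partial_{\bar z}\langle g\rangle+\partial_{\bar w}\langle\bar a g\rangle=0\quad\text{on }N.\tag{5}$$

*Proof.* Define a Radon measure $\lambda$ on $N\times\mathbb C$ by

$$\lambda(\varphi)=\int_{p\in N}\int_{\gamma_p}\varphi(p,a)\,d\bar a.$$

By the definition of $\int_{\gamma_p}$, this measure is a constant multiple of $\partial_a1_{\mathcal I}$, where $\mathcal I=\{(p,a):a\in\Delta_p\}$.

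Let $X=\partial_{\bar z}+\bar a\,\partial_{\bar w}$. Since $\mathcal I$ is invariant under moving $p$ along the line of slope $a$, we have $X1_{\mathcal I}=0$. Also $X$ commutes with $\partial_a$. Hence $X\lambda=0$.

In the coordinates $(z,a,b)$, which preserve volume, $X$ becomes $\partial_{\bar z}$. Thus $X(c\lambda)=0$ for every smooth function $c(a,b)$. By the monotone class theorem, the same holds for every bounded Borel function $c(a,b)$.

The measure $\lambda$ is carried by the supporting lines. On these, $F$ is bounded and holomorphic in $z$. Locally, therefore,

$$F=\sum_j c_j(a,b)(z-z_0)^j,$$

with bounded Borel coefficients and uniform convergence. It follows that $X(F\lambda)=0$.

Finally, $Xg=0$ and the support of $\lambda$ is proper over $N$. Testing $X(F\lambda)=0$ against $\varphi(p)g$, with $\varphi\in C_c^\infty(N)$, gives (5). ∎

Put $\sigma=v_1dv_2-v_2dv_1$, so that $\sigma=da$ when $v=(1,a)$. For $p\in\Omega$ and $c\in\mathbb C^2\setminus\{0\}$ with $[c]\notin\gamma_p$, define

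$$\Lambda(p,c)=\int_{\gamma_p}F\;\overline{\left(\frac{\sigma}{(v\wedge c)^2}\right)} .$$

This function is continuous in $c$. Steps 1 and 2 show that it vanishes for almost every $p$.

### Step 1. For almost every $p\in\Omega$, $\Lambda(p,c)=0$ for all $[c]\in\Delta'_p$.

Fix coordinates as above. For $j\ge0$, let $M_j=\langle\bar a^j\rangle$ on $\Omega\cap P$, and let $M_j=0$ on $P\setminus\Omega$. These functions are locally bounded on $P$. By Lemma 5(b), they tend to $0$ at the flat points of $b\Omega\cap P$. By (5) and Lemma 1, applied after multiplication by a cutoff supported in $P$,

$$\partial_{\bar z}M_j+\partial_{\bar w}M_{j+1}=0\quad\text{on all of }P .$$

Slice $P$ by the lines $z=\text{const}$, and consider the moments

$$m_{j,k,l}(z)=\int_{w\in\mathbb C}M_j(z,w)\,w^k\bar w^{\,l}\qquad(j,k,l\ge0).$$

They are locally bounded on a half-plane, and they vanish for large $|z|$ because $\Omega$ is bounded. They satisfy

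$$\partial_{\bar z}m_{j,k,0}=0,\qquad\partial_{\bar z}m_{j,k,l}=l\,m_{j+1,k,l-1}\quad(l\ge1).$$

By induction on $l$, each moment is holomorphic, and hence zero by the identity principle. The Weierstrass approximation theorem now gives $M_j=0$ almost everywhere. In particular,

$$\langle1\rangle=0\quad\text{a.e. on }\Omega\cap P.\tag{6}$$

Note that $\langle1\rangle(p)=\Lambda(p,(0,1))$. Every $[c]\in\Delta_p'$ is the direction $[(0,1)]$ in some coordinate system for which $p\in P$. Apply (6) to a countable dense subset of $SU(2)$, and use continuity in $c$. This completes Step 1.

### Step 2. For almost every $p\in\Omega$, $\Lambda(p,c)=0$ for all $[c]\in\Delta_p$.

Since $0\in K^\circ$, we have $[p]\in\Delta_p$. Put $G(p)=\Lambda(p,p)$.

A meromorphic $1$-form on $\mathbb P^1$ whose only pole is $[p]$ is exact on $\mathbb P^1\setminus\{[p]\}$, and so is its conjugate. Hence (4), Lemma 3(a) and Lemma 5(b) show that $G$ is bounded and tends to $0$ at every flat point of $b\Omega$. We verify the other hypotheses of Proposition 2 on lines through the origin.

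*Bianalyticity.* Let $Z=\bar z\partial_{\bar z}+\bar w\partial_{\bar w}$. This operator does not depend on the choice of linear coordinates. Since $\bar b=\bar w-\bar a\bar z$, equation (5) gives

$$(Z+1)\langle g\rangle=-\partial_{\bar w}\langle\bar a\bar zg\rangle+\partial_{\bar w}\langle\bar wg\rangle=\partial_{\bar w}\langle\bar bg\rangle .$$

On $\Omega\cap P$ we have $G=\langle\bar b^{-2}\rangle$. Using $(Z+2)\partial_{\bar w}=\partial_{\bar w}(Z+1)$ and (6), we obtain

$$(Z+2)(Z+1)G=\partial_{\bar w}(Z+1)\langle\bar b^{-1}\rangle=\partial_{\bar w}^2\langle1\rangle=0.\tag{7}$$

The half-spaces $P$ cover $\Omega$, so $(Z+2)(Z+1)G=0$ on $\Omega$.

For $p_0\ne0$, put

$$A=\{\zeta\in\mathbb C:\zeta p_0\in\Omega\},\qquad H(\zeta)=\bar\zeta^{\,2}G(\zeta p_0).$$

Along this line $Z=\bar\zeta\partial_{\bar\zeta}$, and $\partial_{\bar\zeta}^2\circ\bar\zeta^{\,2}=(Z+2)(Z+1)$. By (7) and Fubini's theorem, $\partial^2_{\bar\zeta}H=0$ on $A$ for almost every $[p_0]$. After a change on a null set, we thus have $H=U-\bar\zeta B$ with $U$ and $B$ holomorphic. This continuous representative inherits the bound and the boundary limits of the original function. By (F2), for almost every $[p_0]$ the set $A$ is tame and $H$ tends to $0$ at almost every point of $bA$.

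*Moments.* Let $m\ge3$, and let $Q$ be a homogeneous polynomial of degree $m-3$ on $\mathbb C^2$. For $i=1,2$ put

$$J_i(p)=\int_{\gamma_p}F\;\overline{\left(\frac{v_i\,Q(v)\,\sigma}{(v\wedge p)^m}\right)}\quad(p\in\Omega),\qquad J_i=0\ \text{ off }\Omega .$$

As with $G$, these functions are bounded and tend to $0$ at the flat points of $b\Omega$.

On $\Omega\cap P$ we have $(J_1,J_2)=(\langle g\rangle,\langle\bar ag\rangle)$, with $g=\overline{Q(1,a)}\,\bar b^{-m}$. So (5) gives

$$\partial_{\bar z}J_1+\partial_{\bar w}J_2=0 .$$

This equation is invariant under $SU(2)$, because $J$ transforms like $\bar v$. It therefore holds on $\Omega$, and by Lemma 1 it holds on $\mathbb C^2$.

By (F4), there is a compactly supported $u\in L^1(\mathbb C^2)$ with $\bar\partial u=J_1\,d\bar w-J_2\,d\bar z$. The function $u$ is holomorphic near $0$, and

$$Zu=\bar wJ_1-\bar zJ_2=1_\Omega\int_{\gamma_p}F\;\overline{\left(\frac{Q(v)\,\sigma}{(v\wedge p)^{m-1}}\right)} .\tag{8}$$

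For almost every $[p_0]$, equation (8) holds on the line $\mathbb Cp_0$ for all $m$ and all monomials $Q$ simultaneously. By linearity it then holds on that line for all $Q$.

Fix such a $p_0$ and take $Q(v)=(v\wedge p_0)^{m-3}$. At $p=\zeta p_0$, the right side of (8) is $\bar\zeta^{\,3-m}G(\zeta p_0)1_A$. Hence

$$\partial_{\bar\zeta}\,[u(\zeta p_0)]=H(\zeta)\,\bar\zeta^{-m}1_A(\zeta)\quad\text{on }\mathbb C .$$

Since $u$ has compact support, integration against $\zeta^j$ gives (1).

Proposition 2 now gives $H=0$ for almost every $[p_0]$. Thus $G=0$ almost everywhere in $\Omega$.

The origin was an arbitrary point of $K^\circ$. So for each $o\in K^\circ$ we have $\Lambda(p,p-o)=0$ for almost every $p$. Let $o$ run through a countable dense subset of $K^\circ$, and use continuity in $c$. This completes Step 2.

### Step 3. The extension.

For $[c]\in\Delta_p$ and $[c']\in\Delta_p'$, put

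$$E(p;c,c')=-\frac1{2\pi i}\int_{\gamma_p}F\;\overline{d\log\frac{v\wedge c}{v\wedge c'}} .$$

This is antiholomorphic in $c$ and $c'$. For any vector $\dot c$,

$$d\Big(\frac{v\wedge\dot c}{v\wedge c}\Big)=(c\wedge\dot c)\,\frac{\sigma}{(v\wedge c)^2}.$$

So the derivatives of $E$ in $\bar c$ and $\bar c'$ are multiples of $\Lambda(p,c)$ and $\Lambda(p,c')$. Both $\Delta_p$ and $\Delta_p'$ are connected. By Steps 1 and 2, for almost every $p$ the number $E(p;c,c')$ is independent of $c$ and $c'$. Call it $e(p)$.

Let $x\in\overline\Omega\setminus K$. Choose coordinates with $x\in P$, and a slope $s\in\Delta_x$. For $p$ near $x$, the slope $s$ lies in $\Delta_p$ and stays a positive distance from $\gamma_p$. For almost every such $p\in\Omega$,

$$e(p)=-\frac1{2\pi i}\Big\langle\frac1{\bar a-\bar s}\Big\rangle(p).\tag{9}$$

Apply (5) to $g=(\bar a-\bar s)^{-1}$. Since $\bar ag=1+\bar sg$, equation (6) gives

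$$(\partial_{\bar z}+\bar s\,\partial_{\bar w})\,e=0.$$

Using two different values of $s$, we get $\bar\partial e=0$. After a change on a null set, $e$ is therefore holomorphic on $\Omega$. If $K\subset D$, Hartogs' theorem extends $e$ across $K$. In either case $e$ is holomorphic on $D$.

By (9), Lemma 3(a) and the compactness of $bD$, we have $|e|\le C\|f\|_\infty$ near $bD$. The maximum principle gives the same bound on $D$. The constant $C$ depends only on $D$ and $K$. Moreover, $\int_{\gamma_p}d\bar a/(\bar a-\bar s)=-2\pi i$. So (9) and Lemma 5(a) show that $e(p)\to f(x)$ at every flat point $x\in bD$.

Let $\eta>0$, and choose a smooth function $\tilde f$ on $\mathbb C^2$ with $|\tilde f-f|\le\eta$ on $bD$. By Lemma 1, the current

$$\bar\partial(e1_D)-\tilde f\,\bar\partial1_D=\bar\partial\big((e-\tilde f)1_D\big)+1_D\,\bar\partial\tilde f$$

has mass $O(\eta)$. Letting $\eta\to0$ gives $\bar\partial(e1_D)=f\,\bar\partial1_D$.

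Finally, each power $f^k$ also satisfies the hypothesis. Let $e_k$ be the function constructed from it. Then $e_k-e^k$ is bounded and tends to $0$ at the flat points of $bD$. By Lemma 1, $(e_k-e^k)1_D$ is holomorphic with compact support, so $e_k=e^k$. Thus $|e|^k\le C\|f\|_\infty^k$ for all $k$, and $|e|\le\|f\|_\infty$. This proves Proposition 4. ∎

## 6. Proof of the Theorem

Extend $f$ continuously to $\mathbb C^n$, and put $\alpha=f\,\bar\partial1_D$. For $v\in\mathbb C^n$, write $\bar\partial_v=\sum\bar v_j\,\partial/\partial\bar z_j$ and $\alpha_v=f\,\bar\partial_v1_D$.

Fix a two-dimensional complex subspace $\Pi_0$ with basis $v,v'$, and let $\Pi$ range over its translates. (If $n=2$, there is only one.) For smooth $\psi$, Fubini's theorem gives

$$(\bar\partial_v1_D)(\psi)=\int(\bar\partial_v1_{D\cap\Pi})(\psi|_\Pi)\,d\Pi,\tag{10}$$

and likewise for $v'$. By (F1), (F2) and uniform approximation, (10) also holds for continuous $\psi$.

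By (F2), $D\cap\Pi$ is tame for almost every $\Pi$. If $\Pi$ meets $K^\circ$, then $K\cap\Pi$ is a convex body in $\Pi$, and its supporting lines in $\Pi$ support $K$. So for almost every $\Pi$ meeting $K^\circ$, Proposition 4 gives a function $e_\Pi$ with

$$|e_\Pi|\le\|f\|_{C(bD)},\qquad\bar\partial(e_\Pi1_{D\cap\Pi})=f\,\bar\partial1_{D\cap\Pi}\quad\text{on }\Pi.\tag{11}$$

*The current $\alpha$ is $\bar\partial$-closed.* By (10) and (11),

$$\bar\partial_v\alpha_{v'}=\bar\partial_{v'}\alpha_v\quad\text{on the open set }K^\circ+\Pi_0 .$$

For any $p\in\mathbb C^n$, the subspaces $\Pi_0$ with $p\in K^\circ+\Pi_0$ form a nonempty open subset of the Grassmannian. Finitely many of the corresponding bivectors therefore span $\bigwedge^2\mathbb C^n$. Hence $\bar\partial\alpha=0$ near $p$.

*Construction of the extension.* By (F4), $\alpha=\bar\partial e$ for a compactly supported $e\in L^1(\mathbb C^n)$. Testing with product functions and using (10), we get $\bar\partial(e|_\Pi)=f\,\bar\partial1_{D\cap\Pi}$ for almost every translate $\Pi$ of a given $\Pi_0$. Compactly supported solutions are unique. So $e|_\Pi=e_\Pi1_{D\cap\Pi}$ for almost every such $\Pi$ meeting $K^\circ$.

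Countably many of the sets $K^\circ+\Pi_0$ cover $\mathbb C^n$. Therefore, almost everywhere, $|e|\le\|f\|_{C(bD)}$ and $e=0$ outside $D$. Thus $e$ is a bounded holomorphic function on $D$, and

$$\bar\partial(e1_D)=f\,\bar\partial1_D.\tag{12}$$

*Continuity up to the boundary.* A bounded harmonic function on a bounded Lipschitz domain has nontangential limits almost everywhere with respect to surface measure, and it is determined by these limits [HW, Da]. Let $e^*$ be the nontangential limit of $e$.

In a neighbourhood where $bD$ is a Lipschitz graph, let $\nu$ be the inward vertical direction and put $e_t(p)=e(p+t\nu)$. For small $t>0$, the function $e_t$ is holomorphic across $bD$ in a smaller neighbourhood. There $\bar\partial(e_t1_D)=e_t\,\bar\partial1_D$. Letting $t\to0$ and using dominated convergence, we obtain $\bar\partial(e1_D)=e^*\,\bar\partial1_D$.

The current $\bar\partial1_D$ has an almost everywhere nonzero density with respect to surface measure. So (12) gives $e^*=f$ almost everywhere. Hence $e$ is the solution of the Dirichlet problem on $D$ with data $f$. Lipschitz domains are regular for that problem, so $e$ extends continuously to $\overline D$ with boundary values $f$. ∎
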